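\documentclass[11pt, letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\XX}{{\mathcal X}}
\newcommand{\LL}{{\mathcal L}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sha}{Sha}
\numberwithin{equation}{section}

\title{Finite covers and boundary primes of number rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\pagestyle{plain}
\begin{abstract}
We prove that a number field is determined by the Galois group of its maximal extension unramified outside a sufficiently large finite set of rational primes, and that the Neukirch--Uchida theorem holds for every infinite set of rational primes. Two inverted primes already suffice to detect the decomposition groups at the boundary.
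\end{abstract}
\maketitle

\section{Introduction}
Let $K$ be a number field and let $S$ be a set of finite primes of $K$. The finite \'etale covers of the ring $\OO_{K,S}$ of $S$-integers are recorded by the profinite group $\pi_1(\OO_{K,S})=\Gal(K_S/K)$, where $K_S$ is the maximal extension of $K$ unramified at the finite primes outside $S$. When $S$ contains every prime, this group determines $K$, by the theorem of Neukirch \cite{Neu} and Uchida \cite{Uch}. For curves over finite fields, Tamagawa \cite{Tam} showed that it is enough to remove finitely many points. The corresponding question for number fields has, to our knowledge, remained open: the extensions of the Neukirch--Uchida theorem due to Ivanov \cite{Iva17} and Shimizu \cite{Shi22,Shi23} all require a set of primes of nonzero density. Some lower bound on $S$ is necessary, since $\Z$ and $\Z[i]$ are both simply connected. We show that finitely many primes are enough.

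\begin{theorem}\label{thm:main}
For every integer $n\geq1$ and every prime $p$ there is a number $N(n,p)$ with the following property. Let $K$ be a number field of degree at most $n$, and let $m$ be a positive multiple of $p$ with at least $N(n,p)$ distinct prime factors. If $L$ is any number field, $m'$ is any positive integer, and
\[\pi_1(\OO_K[1/m])\cong\pi_1(\OO_L[1/m']),\]
then $\OO_K[1/m]\cong\OO_L[1/m']$. In particular, $K\cong L$.
\end{theorem}

No condition is imposed on how the prime factors of $m$ decompose in $K$. Theorem~\ref{thm:generalS} gives a version for finite sets $S$ which do not come from $\Q$.
\medbreak
We call the primes of $K_S$ above $S$ {\it boundary primes}. An isomorphism $\Phi:\pi_1(\OO_{K,S})\to\pi_1(\OO_{L,T})$ {\it respects the peripheral structure} if it induces a bijection between the decomposition groups of the boundary primes on the two sides. For finite $S$, Ivanov \cite{Iva14} showed that recovering these subgroups is equivalent to recovering a cyclotomic character, and he recovered them under a finiteness hypothesis on Tate--Shafarevich groups. We need no such hypothesis.

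\begin{theorem}\label{thm:peripheral}
Let $S$ and $T$ be finite, and suppose that two distinct rational primes are invertible in both $\OO_{K,S}$ and $\OO_{L,T}$. Then every isomorphism $\pi_1(\OO_{K,S})\to\pi_1(\OO_{L,T})$ respects the peripheral structure.
\end{theorem}

Our strategy comes from the work of Cheetham-West and Yao \cite{CWY} on cusped hyperbolic $3$-manifolds. They observe that an isomorphism of profinite groups identifies the spaces of $\bar\F_p$-representations. If it also matches the peripheral subgroups in a regular way, then it identifies the eigenvalue varieties, and these can be used to recognize the manifold. See also Xu \cite{Xu25,Xu26}. Under the analogy between primes and knots \cite{Mor}, the ring $\OO_{K,S}$ is a link complement and Frobenius elements are longitudes. We transport $p$-adic characters along $\Phi$ and record their values on these longitudes. Theorem~\ref{thm:peripheral} implies that the resulting eigenvalue varieties agree in all finite covers. They are defined by $p$-adic logarithms of $S$-units, and transcendence theory extracts the field from them.
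\medbreak
The same argument removes the density hypothesis from the full Neukirch--Uchida theorem.

\begin{theorem}\label{thm:infinite}
Suppose that infinitely many rational primes are invertible in both $\OO_{K,S}$ and $\OO_{L,T}$. For every isomorphism $\Phi:\pi_1(\OO_{K,S})\to\pi_1(\OO_{L,T})$ there is a unique field isomorphism $\iota:K_S\to L_T$ such that $\Phi(g)=\iota g\iota^{-1}$ for all $g$. It maps $\OO_{K,S}$ onto $\OO_{L,T}$.
\end{theorem}

\begin{remark}
For finite $S$ we prove that $\Phi$ is induced by a field isomorphism on all covers up to a degree which grows with the number of inverted primes (Theorem~\ref{thm:level}). We do not prove this on all of $K_S$. Nor do we know whether two primes always suffice in Theorem~\ref{thm:main}. Our $N(n,p)$ is explicit but very large, and Section 6 gives much smaller bounds for suitably chosen primes.
\end{remark}

\subsection{Organization}
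Section 2 collects the results we quote on decomposition groups, characters and logarithms. Theorem~\ref{thm:peripheral} is proved in Section 3 and Theorem~\ref{thm:main} in Section 4. Section 5 treats infinite sets of primes, and Section 6 contains examples.

\section{Preliminaries}
Homomorphisms and cochains of profinite groups are continuous. We write $G_F$ for the absolute Galois group of a field $F$.

\subsection{Local Galois groups}\label{subsec:local}
Let $k$ be a finite extension of $\Q_q$. The Sylow $q$-subgroups of $G_k$ contain the wild inertia group, so they are not metabelian. For $\ell\neq q$, a Sylow $\ell$-subgroup has the form $P=I\rtimes\Z_\ell$. Here $I\cong\Z_\ell$ is the intersection of $P$ with the inertia group, and it is also the kernel of the $\ell$-adic cyclotomic character on $P$. A closed subgroup of infinite index in $P$ is trivial or isomorphic to $\Z_\ell$. The group $P$ is a Demushkin group with dualizing module $\mu_{\ell^\infty}$ \cite[Chapter VII, \S5]{NSW}. Thus $\varprojlim_jH^2(P,\mu_{\ell^j})\cong\Z_\ell$, and for a compact $\Z_\ell[[P]]$-module $M$,
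\begin{equation}\label{eq:duality}
H^1(P,M)\text{ is Pontryagin dual to }H^1(P,\Hom(M,\mu_{\ell^\infty})).
\end{equation}

\begin{lemma}[{\cite[Proposition 1.2.1]{Moc}}]\label{lem:localiso}
Let $k,k'$ be finite extensions of $\Q_q$. Any isomorphism $G_k\to G_{k'}$ preserves the inertia group, the Frobenius class modulo inertia, and the cyclotomic character. If one exists, then $k$ and $k'$ have the same degree and the same ramification index over $\Q_q$.
\end{lemma}

\subsection{Boundary primes}
Write $G=\pi_1(\OO_{K,S})$, and let $\tilde S$ be the $G$-set of boundary primes. It is profinite when $S$ is finite. The stabilizer $D_v$ of $v\in\tilde S$ is a quotient of $G_{K_v}$. For an open subgroup $U\leq G$ we write $K_U$ for its fixed field, so that $U\backslash\tilde S$ is the set of primes of $K_U$ above $S$.

\begin{lemma}[{Chenevier--Clozel \cite{CC}}]\label{lem:CC}
For distinct primes $p$ and $\ell$, the map $G_{\Q_p}\to\pi_1(\Z[1/p\ell])$ is injective.
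\end{lemma}

\begin{lemma}\label{lem:decomp}
Suppose that distinct primes $p,\ell$ are invertible in $\OO_{K,S}$, and let $v\in\tilde S$.
\begin{enumerate}
\item If $v$ lies above an invertible rational prime, then $G_{K_v}\to D_v$ is an isomorphism.
\item In all cases, the kernel of $G_{K_v}\to D_v$ has order prime to $\ell$.
\item If $v\mid\ell$, the field $K_S\cap\Q_\ell$, formed in the completion at $v$, has infinite degree over $\Q$. The set $\tilde S$ is infinite.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from Lemma~\ref{lem:CC}, and gives (2) for $v\mid\ell$. If $v\nmid\ell$, choose $x\in\OO_{K,S}^\times$ with $\ord_vx\neq0$. A Sylow $\ell$-subgroup of $G_{K_v}$ is a torsion-free $\ell$-adic Lie group of dimension two. Its image in $\Gal(K(\mu_{\ell^\infty},x^{1/\ell^\infty})/K)$ also has dimension two, so it injects into $D_v$. This proves (2).

For (3), it suffices to see that a decomposition group at $\ell$ is not open in $\pi_1(\Z[1/p\ell])$. If it were, it would contain an open subgroup of $G_{\Q_p}$. But its Sylow $p$-subgroups are metabelian.
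\end{proof}

If $\ell$ is invertible and $K_U$ is totally imaginary, the Kummer sequence and \cite[(8.3.11)]{NSW} give an exact sequence
\begin{equation}\label{eq:brauer}
0\to\Cl_S(K_U)/\ell^j\to H^2(U,\mu_{\ell^j})\xrightarrow{\ \mathrm{inv}\ }\bigoplus_{U\backslash\tilde S}\Z/\ell^j\xrightarrow{\ \sum\ }\Z/\ell^j\to0.
\end{equation}
Here $\Cl_S$ is the $S$-class group, which is finite. Corestriction induces the norm on class groups, and it adds up the local invariants lying above a given prime.

\subsection{Characters and the eigenvalue variety}
Fix a prime $p$ and an embedding $\bar\Q\subset\C_p$, and let $\log$ be the $p$-adic logarithm. Put
\[\Sigma_K=\Hom(K,\bar\Q),\qquad Y(K)=\Hom(G_K,\Z_p),\qquad H(K)=Y(K)\otimes_{\Z_p}\C_p.\]
These additive characters are unramified outside $p$. Hence $Y(K)=\Hom(G,\Z_p)$ when $p$ is invertible in $\OO_{K,S}$.

By class field theory, each $\eta\in H(K)$ has a {\it weight} $a\in\C_p^{\Sigma_K}$, which describes $\eta$ on the inertia groups above $p$. It satisfies
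\begin{equation}\label{eq:weight}
\sum_v\ord_v(x)\,\eta(F_v)=\sum_{\sigma\in\Sigma_K}a_\sigma\log\sigma(x)
\end{equation}
for all $x\in K^\times$ prime to $p$, where $F_v$ is a Frobenius element at $v$. The map $\eta\mapsto a$ is injective and commutes with automorphisms of $K$. Its image consists of those $a$ for which the right side of \eqref{eq:weight} vanishes on $\OO_K^\times$. So $Y(K)$ is free of rank
\[d(K)=[K:\Q]-r_p(K),\]
where the $p$-adic rank $r_p(K)$ of the units is at most their rank $r(K)$. If $K$ is totally imaginary of degree $n$, then $d(K)\geq n/2+1$.

The {\it eigenvalue map} sends $\eta$ to the family $(\eta(F_v))_v$, where $v$ runs over the primes of $S$ not above $p$. Its image is the logarithmic form of the {\it eigenvalue variety}.

\subsection{Logarithms of algebraic numbers}
Let $\LL\subset\C_p$ be the $\Q$-vector space of $p$-adic logarithms of nonzero algebraic numbers.

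\begin{lemma}[{Waldschmidt--Masser, see \cite{Wal81,Das}}]\label{lem:WM}
Let $M$ be a $d\times s$ matrix over $\LL$ of rank less than $ds/(d+s)$. After multiplication on both sides by invertible rational matrices, $M$ has a $d_0\times s_0$ block of zeros with $d_0/d+s_0/s>1$.
\end{lemma}

\begin{lemma}[{Waldschmidt \cite{Wal84}}]\label{lem:half}
Every number field $F$ satisfies $r_p(F)\geq r(F)/2$.
\end{lemma}

The next consequence of Lemma~\ref{lem:WM} is known. It goes back to Emsalem \cite{Ems}, who used it to study primes that split in $\Z_p$-extensions.

\begin{lemma}\label{lem:emsalem}
If $V\subset\C_p^d$ is a subspace with $V\cap\Q^d=0$, then $\dim_\Q(V\cap\LL^d)\leq d(d-1)$.
\end{lemma}
\begin{proof}
We use induction on $d$, the case $d\leq1$ being clear. Suppose that $V\cap\LL^d$ contains $s>d(d-1)$ vectors independent over $\Q$. Their matrix has rank at most $d-1<ds/(d+s)$. By Lemma~\ref{lem:WM}, a rational subspace of some dimension $d'<d$ contains more than $sd'/d\geq d'(d'-1)$ independent vectors of $V\cap\LL^d$. This contradicts the inductive hypothesis.
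\end{proof}

\section{Detecting the peripheral structure}
Fix an isomorphism $\Phi:\pi_1(\OO_{K,S})\to\pi_1(\OO_{L,T})$ and use it to identify both groups with a single group $G$. From now on, {\it invertible} means invertible in both rings, and we assume that at least two rational primes are invertible. The sets $S$ and $T$ may be infinite until Lemma~\ref{lem:module}.

We say that $v\in\tilde S$ and $w\in\tilde T$ are {\it matched} if $D_v=D_w$. For an invertible prime $\ell$, let $\chi_K,\chi_L:G\to\Z_\ell^\times$ be the two cyclotomic characters, and put $\psi=\chi_L\chi_K^{-1}$. Call an open normal subgroup $U$ {\it small} if $K_U$ and $L_U$ are totally imaginary and contain $\mu_\ell$, and $U$ has at least three orbits on each of $\tilde S$ and $\tilde T$. By Lemma~\ref{lem:decomp}(3), every open subgroup contains a small one.

The first two lemmas follow the method of Neukirch \cite{Neu}, as adapted by Ivanov \cite{Iva14}.

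\begin{lemma}\label{lem:sylow}
Let $\ell$ be invertible, let $v\in\tilde S$, and let $P$ be a Sylow $\ell$-subgroup of $D_v$. There is at most one $w\in\tilde T$ fixed by an open subgroup of $P$, and any such $w$ is matched with $v$.
\end{lemma}
\begin{proof}
Let $U$ be small with $U\cap P\subset D_w$. Let $N_v$ be the kernel of $H^2(U,\F_\ell)\to H^2(U\cap D_v,\F_\ell)$. By Lemma~\ref{lem:decomp}(2), it is the kernel of the local invariant at $v$. By \eqref{eq:brauer} it is a hyperplane. Since there are at least three orbits, $N_v=N_{v'}$ holds only if $Uv=Uv'$. So the stabilizer of $N_v$ in $G$ is $UD_v$. The same statements hold for $N_w$.

As $U\cap P$ is a Sylow subgroup of $U\cap D_v$, the hyperplane $N_v$ is also the kernel of restriction to $U\cap P$. Hence $N_w\subset N_v$, and so $N_w=N_v$. This determines $Uw$ and gives $UD_v=UD_w$. Now let $U$ shrink to the identity.
\end{proof}

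In particular, a prime is matched with at most one prime, and being matched is not affected by passing to an open subgroup of $G$.

\begin{lemma}\label{lem:psi}
Let $\ell$ be invertible and let $v\in\tilde S$ with $v\nmid\ell$. If $\psi(D_v)$ is finite, then $v$ is matched.
\end{lemma}
\begin{proof}
Choose $U$ small with $\psi$ trivial on $U\cap D_v$, and let $P$ be a Sylow $\ell$-subgroup of $U\cap D_v$. By \eqref{eq:brauer} there is $\xi\in H^2(U,\F_\ell)$ with $\xi|_P\neq0$.

Suppose that $v$ is not matched. By Lemma~\ref{lem:sylow}, each group $P\cap D_w$ has infinite index in $P$, so $\xi$ vanishes on it. Thus $\xi$ vanishes on $U'\cap D_w$ for some open $U'$ with $P\subset U'\subset U$, and this $U'$ works for all primes in the open set $U'w$. The class $\xi$ already vanishes on $U\cap D_w$ for all $w$ outside finitely many $U$-orbits. By compactness, one $U'$ works for all $w\in\tilde T$.

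By \eqref{eq:brauer} for $L$, the class $\xi|_{U'}$ comes from the finite group $\Cl_T(L_{U'})$. It is therefore the reduction of a torsion element of $\varprojlim_jH^2(U',\Z/\ell^j(\chi_L))$. On $P$ we have $\chi_L=\chi_K$, so $\varprojlim_jH^2(P,\Z/\ell^j(\chi_L))\cong\Z_\ell$ is torsion-free. Hence $\xi|_P=0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:spread}
Let $\ell$ be invertible.
\begin{enumerate}
\item If $v\mid\ell$ is matched with $w$, then $w\mid\ell$, and $\Phi$ restricts to an isomorphism $G_{K_v}\to G_{L_w}$.
\item If every $v\in\tilde S$ above $\ell$ is matched, then every $v\in\tilde S$ is matched.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), the Sylow $\ell$-subgroups of $D_w=D_v\cong G_{K_v}$ are not metabelian. So $w\mid\ell$, and Lemma~\ref{lem:decomp}(1) applies to $w$. In (2), Lemma~\ref{lem:localiso} shows that $\psi$ is trivial on $D_v$ for every $v\mid\ell$. Every $\Z_\ell$-extension of $K$ ramifies above $\ell$, so $\psi$ has finite image. Now apply Lemma~\ref{lem:psi}.
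\end{proof}

It remains to match the primes above one invertible prime, without knowing anything about $\psi$. The model is Johannson's theorem \cite{Joh} that a homotopy equivalence of $3$-manifolds can fail to preserve the boundary only along essential annuli. Our use of a vanishing first cohomology group is in the spirit of Kropholler and Roller \cite{KR}. An annulus corresponds to an element of $G$ fixing two boundary primes.

For finite $S$, put $\Z_\ell[[\tilde S]]=\varprojlim_U\Z_\ell[U\backslash\tilde S]$, and let $\Delta_S$ be the kernel of the augmentation $\Z_\ell[[\tilde S]]\to\Z_\ell$. The next lemma rests on the standard description of the dualizing module of $G$, compare \cite[Chapter X]{NSW}.

\begin{lemma}\label{lem:module}
If $S,T$ are finite and $\ell$ is invertible, then $\Delta_T\cong\Delta_S\otimes\psi$ as compact $G$-modules.
\end{lemma}
\begin{proof}
Take the inverse limit of the sequences of finite groups \eqref{eq:brauer} over open normal $U$, along corestriction. The class groups have limit zero, because the norm map from the Hilbert $S$-class field is zero. Hence $\varprojlim_UH^2(U,\mu_{\ell^j})\cong\Delta_S/\ell^j$. Once $K_U$ contains $\mu_{\ell^j}$, we have $H^2(U,\mu_{\ell^j})=H^2(U,\Z/\ell^j)\otimes\mu_{\ell^j}$. It follows that
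\[\varprojlim_{U,j}H^2(U,\Z/\ell^j)\cong\Delta_S\otimes\chi_K^{-1}.\]
The left side depends only on $G$, so it is also isomorphic to $\Delta_T\otimes\chi_L^{-1}$.
\end{proof}

\begin{lemma}\label{lem:annuli}
Let $S,T$ be finite and let $p\neq\ell$ be invertible. Let $v\in\tilde S$ lie above $p$, and let $P=I\rtimes\Z_\ell$ be a Sylow $\ell$-subgroup of $D_v$. If $1\neq g\in P$ fixes a prime $v'\in\tilde S$ other than $v$, then $\chi_K(g)$ has infinite order and $\psi(g)$ has finite order.
\end{lemma}
\begin{proof}
The element $v-v'\in\Delta_S$ is fixed by $g$. By Lemma~\ref{lem:module}, $\Delta_T$ contains a nonzero eigenvector of $g$ with eigenvalue $\psi(g)$. Its image in $\Z_\ell[U\backslash\tilde T]$ is nonzero for some open normal $U$, and $g$ acts there with finite order. So $\psi(g)$ has finite order.

For the other claim we must show that $g\notin I$. Suppose that $g\in I$. Then $g$ fixes $\mu_{\ell^\infty}$, and the $\ell$-adic tame character at $v$ takes a value of infinite order on $g$. Hence, for an $S$-unit $x\in K_S$ fixed by $g$,
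\begin{equation}\label{eq:roots}
g\text{ fixes all $\ell$-power roots of }x\iff\ord_vx=0.
\end{equation}
The same holds for every nontrivial power of $g$.

Suppose that $v'\nmid\ell$. In a finite extension $K'\subset K_S$ of $K$ which separates $v$ from $v'$, choose an $S$-unit $x$ with $\ord_{v'}x=0$ and $\ord_vx\neq0$. Replace $g$ by a nontrivial power fixing $K'$. The $\ell$-power roots of $x$ lie in $K'_{v'}(\mu_{\ell^\infty})$, so $g$ fixes them. This contradicts \eqref{eq:roots}.

Suppose that $v'\mid\ell$, and work in the completion at $v'$. By Lemma~\ref{lem:decomp}(3) and Dirichlet's theorem, $K_S\cap\Q_\ell$ contains an algebraic unit $u$ of infinite order. By \eqref{eq:roots}, $g$ fixes the field $\Q_\ell(\mu_{\ell^\infty},u^{1/\ell^\infty})$. The closure of $u^{\Z}$ is open in $\Z_\ell^\times$, so it contains $p^c$ for some $c\geq1$. All $\ell$-power roots of $p^c$ then lie in this field. Since $\ord_vp^c\neq0$, this again contradicts \eqref{eq:roots}.
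\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:peripheral}]
Take $p,\ell,v$ and $P$ as in Lemma~\ref{lem:annuli}. We claim that $H^1(P,\Delta_T)=0$.

Put $B=\Q_\ell/\Z_\ell(\chi_K\psi^{-1})$, and write $C(Z,B)$ for the locally constant functions from $Z$ to $B$. By Lemma~\ref{lem:module} and \eqref{eq:duality}, the group $H^1(P,\Delta_T)$ is dual to $H^1(P,C(\tilde S,B)/B)$. Since $P$ fixes $v$, we can identify $C(\tilde S,B)/B$ with the module of functions vanishing at $v$. This is the union of the modules $C(Z,B)$, where $Z$ runs over the compact open $P$-stable subsets of $\tilde S\setminus\{v\}$.

Let $z\in Z$. By Lemma~\ref{lem:annuli}, the stabilizer $P_z$ meets $I$ trivially. So it is either trivial or isomorphic to $\Z_\ell$. In the second case a generator $g$ acts on $B$ by the scalar $\chi_K(g)\psi(g)^{-1}\neq1$, and $H^1(P_z,B)=B/(g-1)B=0$ because $B$ is divisible. In both cases Shapiro's lemma gives $H^1(P,C(Pz,B))=0$.

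Now $C(Pz,B)$ is the direct limit of the $C(Z',B)$ over the compact open $P$-stable neighborhoods $Z'$ of $Pz$. So any class in $H^1(P,C(Z,B))$ vanishes on such a neighborhood of each orbit. By compactness, $Z$ is a finite disjoint union of compact open $P$-stable sets on which the class vanishes. This proves the claim.

By the claim, $\Z_\ell[[\tilde T]]$ contains a $P$-invariant element of augmentation $1$. As $P$ is a pro-$\ell$ group, it has a fixed point in $U\backslash\tilde T$ for every open normal $U$, and hence a fixed point in $\tilde T$. By Lemma~\ref{lem:sylow}, $v$ is matched. This holds for all $v\mid p$, so every prime of $\tilde S$ is matched by Lemma~\ref{lem:spread}. By symmetry, so is every prime of $\tilde T$.
\end{proof}

\section{Detecting the number field}
In this section $S$ and $T$ are arbitrary. We assume that $\Phi$ respects the peripheral structure, and that $p$ and at least one other prime are invertible. These assumptions pass to open subgroups of $G$. The isomorphism $\Phi$ induces $\Phi_*:Y(K)\to Y(L)$, which we use to identify $H(K)$ with $H(L)$. Thus each $\eta$ has two weights, $a\in\C_p^{\Sigma_K}$ and $b\in\C_p^{\Sigma_L}$.

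The first lemma is the counterpart of the equality of eigenvalue maps in \cite{CWY}. Preservation of Frobenius elements plays the role of regularity.

\begin{lemma}\label{lem:eigen}
We have $[K:\Q]=[L:\Q]$. Let $v\in S$ lie above an invertible prime $q\neq p$, and let $w\in T$ be the corresponding prime. Then $w\mid q$, the primes $v$ and $w$ have the same ramification index over $q$, and $\eta(F_v)=\eta(F_w)$ for all $\eta\in H(K)$.
\end{lemma}
\begin{proof}
Apply Lemmas~\ref{lem:spread}(1) and~\ref{lem:localiso}. For the first claim, add up the local degrees above $p$.
\end{proof}

For each rational prime $q$, fix a prime $\mathfrak q$ of $\bar\Q$ above it. For a prime $v\mid q$ of $K$, put $\Sigma(v)=\{\sigma\in\Sigma_K:\sigma^{-1}\mathfrak q=v\}$. The next proposition turns the equality of eigenvalues into a relation which is invariant under $G_\Q$.

\begin{proposition}\label{prop:key}
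Let $n=[K:\Q]$ and $s=4n^2$. Let $v_1,\dots,v_s\in S$ lie above distinct invertible primes $q_1,\dots,q_s$ other than $p$, and let $w_1,\dots,w_s\in T$ be the corresponding primes. There is an index $j$ such that the weights of every $\eta\in H(K)$ satisfy
\begin{equation}\label{eq:key}
\sum_{\sigma\in\Sigma(v_j)}a_{g\sigma}=\sum_{\tau\in\Sigma(w_j)}b_{g\tau}\qquad\text{for all }g\in G_\Q.
\end{equation}
\end{proposition}
\begin{proof}
Let $V\subset\C_p^{\Sigma_K}\oplus\C_p^{\Sigma_L}=\C_p^{2n}$ be the space of pairs $(\xi,\xi')$ such that $\sum a_\sigma\xi_\sigma=\sum b_\tau\xi'_\tau$ for every $\eta$. Put $W=V\cap\Q^{2n}$. Choose $h\geq1$ and generators with $v_i^h=(x_i)$ and $w_i^h=(y_i)$ for all $i$. By \eqref{eq:weight} and Lemma~\ref{lem:eigen}, the vectors
\[\xi_i=\big((\log\sigma x_i)_\sigma,(\log\tau y_i)_\tau\big)\in\LL^{2n}\]
lie in $V$. The image of $V$ in $(\Q^{2n}/W)\otimes\C_p$ contains no nonzero rational vector. By Lemma~\ref{lem:emsalem} there are integers $c_i$, not all zero, with $\sum c_i\xi_i\in W\otimes\C_p$. Choose $j$ with $c_j\neq0$, and put $x=\prod x_i^{c_i}$ and $y=\prod y_i^{c_i}$.

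Let $(\alpha,\beta)\in\Z^{2n}$ be orthogonal to $W$. The algebraic number
\[\prod_\sigma\sigma(x)^{\alpha_\sigma}\prod_\tau\tau(y)^{\beta_\tau}\]
is a $p$-adic unit with logarithm zero, so it is a root of unity. Its valuation at $g\mathfrak q_j$ is therefore zero. Since the $q_i$ are distinct and $v_j,w_j$ have the same ramification index, this says that
\[\sum_{\sigma\in g\Sigma(v_j)}\alpha_\sigma+\sum_{\tau\in g\Sigma(w_j)}\beta_\tau=0.\]
This holds for all such $(\alpha,\beta)$. So the pair formed by the indicator functions of $g\Sigma(v_j)$ and $g\Sigma(w_j)$ lies in $W\subset V$, which is \eqref{eq:key}.
\end{proof}

If $q_j$ is inert in $K$, then \eqref{eq:key} says very little. We therefore apply it in an abelian cover, where it identifies two induced representations. The idea of recovering a field from a single induced character is taken from \cite{CdSLMS}.

Until the end of Proposition~\ref{prop:iota}, assume that $K$ is totally imaginary of degree $n\geq16$. Let $Q=Q(n,p)$ be the least power of $p$ greater than $4n^3(n!)^{4n}$. Put $\XX=Y(K)/QY(K)$, and view its elements as characters with values in $\Z/Q\cong\mu_Q\subset\C_p^\times$. Let $\Omega\subset\bar\Q$ be the compositum of the Galois closures of $K$ and $L$, so that $e=[\Omega:\Q]\leq(n!)^2$. An embedding $s\in\Sigma_K$ carries $\lambda\in\XX$ to a character $s_*\lambda$ of $G_{sK}$. We call $\lambda$ {\it generic} if these $n$ characters have distinct restrictions to $G_\Omega$.

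\begin{lemma}\label{lem:generic}
The proportion of elements of $\XX$ which are not generic is less than $(2nQ)^{-2}$.
\end{lemma}
\begin{proof}
Put $d=d(K)\geq n/2+1$. We first check that $d(F)\leq d-3$ for every proper subfield $F\subset K$. If $[F:\Q]\leq n/3$, then $d(F)\leq n/3\leq n/2-2$. If $[F:\Q]=n/2$, then $r(F)\geq3$. So $r_p(F)\geq2$ by Lemma~\ref{lem:half}, and again $d(F)\leq n/2-2$.

Regard $K$ as a subfield of $\Omega$. If $\lambda$ is not generic, then $\lambda|_{G_\Omega}$ is fixed by the group generated by $\Gal(\Omega/K)$ and one of its $n-1$ nontrivial cosets. This group is $\Gal(\Omega/F)$ for a proper subfield $F\subset K$. Restriction gives inclusions $Y(F)\subset Y(K)\subset Y(\Omega)$. For a lift $y\in Y(K)$ of $\lambda$, we have
\[[\Omega:F]\,y=\sum_{g\in\Gal(\Omega/F)}g_*y+Qz\qquad\text{with }z\in Y(\Omega).\]
The sum lies in $Y(F)$, since it is a corestriction. Hence $z$ is fixed by $\Gal(\Omega/K)$, and so $[\Omega:K]z\in Y(K)$. It follows that $e^2y\in Y(F)+QY(K)$.

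For a given $F$, this leaves at most $e^{2d}Q^{d(F)}\leq(n!)^{4n}Q^{d-3}$ choices of $\lambda$. As $|\XX|=Q^d$, the proportion in question is at most $n(n!)^{4n}Q^{-3}<(2nQ)^{-2}$.
\end{proof}

For a field isomorphism $\iota:K\to L$, let $\XX_\iota\subset\XX$ be the subgroup on which $\iota_*$ and $\Phi_*$ agree modulo $Q$.

\begin{proposition}\label{prop:iota}
Suppose that at least $4n^2Q^{3n}$ primes other than $p$ are invertible. Then there is exactly one isomorphism $\iota:K\to L$ with $[\XX:\XX_\iota]\leq2nQ$.
\end{proposition}
\begin{proof}
Let $K'/K$ and $L'/L$ be the abelian extensions cut out by $\XX$, and let $A$ be their common Galois group. They are unramified outside $p$, and $|A|\leq Q^n$. Choose a prime of $K'$ above each invertible $q\neq p$. At least $4[K':\Q]^2$ of these primes have the same Frobenius element $\phi\in A$. By Proposition~\ref{prop:key} for $K'$ and $L'$, one of them, say $v$, satisfies \eqref{eq:key} together with its partner $w$.

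Let $\lambda\in\XX$ be generic with $\lambda(\phi)=1$. We claim that $\lambda\in\XX_\iota$ for some isomorphism $\iota:K\to L$. Consider
\[R_K=\{a\in\C_p^{\Sigma_{K'}}:a_{\sigma\gamma}=\lambda(\gamma)a_\sigma\text{ for all }\sigma\in\Sigma_{K'},\ \gamma\in A\},\]
on which $G_\Q$ acts by $(ga)_\sigma=a_{g^{-1}\sigma}$. It is the direct sum of $n$ lines, consisting of the functions supported above the various $s\in\Sigma_K$. The group $G_\Q$ permutes these lines transitively, and $G_{sK}$ acts on the line above $s$ by $(s_*\lambda)^{-1}$. Since $\lambda$ is generic, $R_K$ is irreducible and these are its only $G_\Omega$-stable lines. Define $R_L\subset\C_p^{\Sigma_{L'}}$ in the same way.

By Dirichlet's theorem, each character of $A$ occurs at most $n/2$ times in $\OO_{K'}^\times\otimes\C_p$. So some nonzero $a\in R_K$ annihilates the logarithms of the units, and is the weight of some $\eta\in H(K')$. Both weight maps commute with $A$, so the other weight $b$ of $\eta$ lies in $R_L$.

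The linear form $a'\mapsto\sum_{\sigma\in\Sigma(v)}a'_\sigma$ is nonzero on $R_K$. Indeed, for $\sigma\in\Sigma(v)$ we have $\Sigma(v)\cap\sigma A=\sigma\langle\phi\rangle$, and elements of $R_K$ are constant on this coset. By irreducibility, the left side of \eqref{eq:key} is a nonzero matrix coefficient of $R_K$, as a function of $g^{-1}$. The right side is a matrix coefficient of $R_L$. Both representations have finite image, so $R_K$ is a constituent of $R_L$. As both have dimension $n$, they are isomorphic.

Such an isomorphism carries the line above some $s\in\Sigma_K$ to the line above some $t\in\Sigma_L$. These lines have the same stabilizer, which acts on them by the same character. That is, $sK=tL$ and $s_*\lambda=t_*\Phi_*\lambda$. The claim follows with $\iota=t^{-1}s$.

The characters with $\lambda(\phi)=1$ form a subgroup of index at most $Q$. By Lemma~\ref{lem:generic}, the generic ones among them make up at least $1/(2Q)$ of $\XX$. There are at most $n$ isomorphisms $K\to L$, so one of them has $[\XX:\XX_\iota]\leq2nQ$.

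If $\iota'$ also has this property, then $\XX_\iota\cap\XX_{\iota'}$ has index at most $(2nQ)^2$. By Lemma~\ref{lem:generic} it contains a generic character. This character is fixed by the automorphism $\iota^{-1}\iota'$ of $K$, so $\iota'=\iota$.
\end{proof}

We now drop the assumptions on $K$. Put $n_1=np^5$ and
\[N(n,p)=1+4n_1^2\,Q(n_1,p)^{3n_1}.\]

\begin{theorem}\label{thm:level}
Suppose that $\Phi$ respects the peripheral structure and that at least $N(n,p)$ primes, including $p$, are invertible. For every open normal subgroup $U$ with $[K_U:\Q]\leq n$, there is an isomorphism $\iota:K_U\to L_{\Phi(U)}$ such that $\iota g=\Phi(g)\iota$ for all $g\in\pi_1(\OO_{K,S})$. In particular, $\iota(K)=L$.
\end{theorem}
\begin{proof}
Shrink $U$ so as to replace $K_U$ by $K_U(\mu_{p^5})$. This field is totally imaginary, of degree between $16$ and $n_1$. Let $\iota$ be given by Proposition~\ref{prop:iota} for $\Phi|_U$. Given $g$, put $\iota'=\Phi(g)\iota g^{-1}$. Since $\Phi_*g_*=\Phi(g)_*\Phi_*$ on $Y(K_U)$, we have $\XX_{\iota'}=g_*\XX_\iota$. Uniqueness gives $\iota'=\iota$. Now restrict $\iota$ to the original fixed field.
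\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A prime $q$ divides $m$ if and only if $\pi_1(\OO_K[1/m])$ surjects onto $\Z_q$. So $m$ and $m'$ have the same prime factors. Theorems~\ref{thm:peripheral} and~\ref{thm:level} give $K\cong L$.
\end{proof}

\begin{theorem}\label{thm:generalS}
For every number field $K$ and prime $p$ there is a number $N$ with the following property. Let $L$ be a number field, and let $S,T$ be finite sets such that at least $N$ rational primes, including $p$, are invertible in both $\OO_{K,S}$ and $\OO_{L,T}$. If $\pi_1(\OO_{K,S})\cong\pi_1(\OO_{L,T})$, then $\OO_{K,S}\cong\OO_{L,T}$.
\end{theorem}
\begin{proof}
Put $K_0=K(\mu_{p^5})$. Let $\XX$ be the character group attached to $K_0$ above, and let $K'/K_0$ be the extension it cuts out. Let $h$ be the class number of $K$, and choose $p^c>h$. We take $N=N(p^{2c}[K':\Q],p)$.

By Theorem~\ref{thm:peripheral}, the isomorphism respects the peripheral structure, and so $|S|=|T|$. Let $\iota$ be the isomorphism on $K_0$ given by Proposition~\ref{prop:iota}. It maps $K$ to $L$, as in the proof of Theorem~\ref{thm:level}.

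Let $v\in S$ with $v\nmid p$, and write $v^h=(x)$. The field $K'(\mu_{p^c},x^{1/p^c})\subset K_S$ is Galois over $K$ and ramified at $v$. Theorem~\ref{thm:level} gives an equivariant isomorphism $\iota_v$ from it onto a subfield of $L_T$. Since its domain contains $K'$, the restriction of $\iota_v$ to $K_0$ agrees with $\Phi_*$ on all of $\XX$. So this restriction is $\iota$. Hence $\iota(v)$ ramifies in $L_T$, and $\iota(v)\in T$. Thus $\iota(S)\subset T$, and equality follows by counting.
\end{proof}

\section{The case of infinitely many primes}
Lemma~\ref{lem:module} requires $S$ and $T$ to be finite. For infinite sets we replace it by a count of local invariants.

\begin{lemma}\label{lem:almostall}
Suppose that at least two primes are invertible. Then the unmatched primes of $\tilde S$ lie above finitely many primes of $K$.
\end{lemma}
\begin{proof}
Let $\ell$ be an odd invertible prime. After passing to an open subgroup, we may assume that $K$ and $L$ contain $\mu_\ell$. Put $B=\Q_\ell/\Z_\ell(\chi_K)$. By \eqref{eq:brauer}, $H^2(G,B)$ is the group of elements of sum zero in $\bigoplus_S\Q_\ell/\Z_\ell$. Let $E$ be the group of classes killed by $\ell$ whose invariants vanish at all matched primes. It suffices to show that $E$ is finite.

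Let $w\in\tilde T$. By local duality, $H^2(L_w,B)$ is dual to $H^0(L_w,\Z_\ell(\psi))$. So it vanishes unless $\psi$ is trivial on $D_w$, in which case it is $\Q_\ell/\Z_\ell$. If $\psi$ is trivial on $D_w$ and $w\nmid\ell$, then $w$ is matched, by Lemma~\ref{lem:psi} with $K$ and $L$ exchanged. Therefore $E$ restricts to zero at every $w\nmid\ell$. So a subgroup of finite index in $E$ lies in the group $\Sha^2(B)$ of classes which are locally trivial at all primes of $T$.

A class with finite coefficients has only finitely many nonzero localizations, so $\Sha^2(B)=\varinjlim_j\Sha^2(B[\ell^j])$. By Poitou--Tate duality \cite[(8.6.7)]{NSW}, the group $\Sha^2(B[\ell^j])$ is dual to $\Sha^1(\Z/\ell^j(\psi))$. The character $\psi$ takes values in $1+\ell\Z_\ell\cong\Z_\ell$, so it factors through the maximal pro-$\ell$ quotient $\Pi$ of $\pi_1(\OO_L[1/\ell])$. Locally trivial classes are unramified, so
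\[\Sha^1(\Z/\ell^j(\psi))\subset H^1(\Pi,\Z/\ell^j(\psi)).\]
The group $\Pi$ has a finite number $c$ of generators, and the right side is a subquotient of $(\Z/\ell^j)^c$. Hence every finite subgroup of $\Sha^2(B)$ is generated by $c$ elements, and $E$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:infinite}]
By Lemma~\ref{lem:almostall}, there is an invertible prime above which all primes of $\tilde S$ are matched. By Lemma~\ref{lem:spread} and symmetry, $\Phi$ respects the peripheral structure. Fix an invertible prime $p$. For every open normal $U$, the finite set of equivariant isomorphisms $K_U\to L_{\Phi(U)}$ is nonempty by Theorem~\ref{thm:level}. An element of the inverse limit of these sets is the required $\iota$.

Any such $\iota$ satisfies $\iota_*=\Phi_*$ on every $Y(K_U)$. By Proposition~\ref{prop:iota}, this determines $\iota$ on all sufficiently large $K_U$, so $\iota$ is unique. Finally, Lemma~\ref{lem:decomp}(2) shows that $S$ and $T$ are exactly the sets of finite primes which ramify in $K_S$ and $L_T$. Hence $\iota(S)=T$.
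\end{proof}

\section{Examples}
Call $\OO_K[1/m]$ {\it rigid} if every ring $\OO_L[1/m']$ with an isomorphic fundamental group is isomorphic to it. As in the proof of Theorem~\ref{thm:main}, $m$ and $m'$ have the same prime factors, so rigidity amounts to $K\cong L$. When enough inverted primes have a factor of degree one, Proposition~\ref{prop:key} can be used without passing to a cover.

\begin{theorem}
Let $K$ be totally imaginary of degree $n$. If $m$ has more than $4n^2$ prime factors $q$ such that $K$ embeds in $\Q_q$, then $\OO_K[1/m]$ is rigid.
\end{theorem}
\begin{proof}
Take one of these primes as $p$, and choose primes $v_i$ of local degree one above $4n^2$ of the others. Theorem~\ref{thm:peripheral} applies, and the $w_i$ also have local degree one. Proposition~\ref{prop:key} gives $\sigma\in\Sigma_K$ and $\tau\in\Sigma_L$ such that $a_{g\sigma}=b_{g\tau}$ for all $g$ and $\eta$. So the function $g\mapsto a_{g\sigma}$ is right invariant under $G_{\sigma K}$ and $G_{\tau L}$. It is therefore right invariant under $G_F$, where $F=\sigma K\cap\tau L$. This gives $[F:\Q]\geq d(K)>n/2$, and so $\sigma K=F=\tau L$.
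\end{proof}

For imaginary quadratic fields two primes can be enough. For instance, the next result shows that $\Z[i,1/10]$ is rigid.

\begin{theorem}
Let $K$ be imaginary quadratic. If $m$ has at least two prime factors, one of which splits in $K$, then $\OO_K[1/m]$ is rigid.
\end{theorem}
\begin{proof}
Let $p=v\bar v$ be the split prime. By Theorem~\ref{thm:peripheral} and Lemma~\ref{lem:localiso}, $L$ is quadratic and $p=w\bar w$ splits in it, with $w$ corresponding to $v$. Let $\sigma$ and $\tau$ be the embeddings into $\Q_p$ given by $v$ and $w$.

Since $\OO_K^\times$ is finite, there is $\eta\in H(K)$ of weight $(1,0)$. It agrees with the logarithm of the cyclotomic character on the inertia group at $v$, and it is unramified at $\bar v$. By Lemma~\ref{lem:localiso}, it has the same description at $w$ and $\bar w$, and $\eta(F_{\bar v})=\eta(F_{\bar w})$. Write $\bar v^h=(x)$ and $\bar w^h=(y)$. The reciprocity law gives
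\[\log\sigma(x)=h\,\eta(F_{\bar v})=h\,\eta(F_{\bar w})=\log\tau(y).\]
Both $\sigma(x)$ and $\tau(y)$ lie in $\Z_p^\times$, so $\sigma(x^c)=\tau(y^c)$ for some $c\geq1$. As $x^c\notin\Q$, we conclude that $\sigma K=\tau L$.
\end{proof}

\end{document}
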